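\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\theoremstyle{definition}
\newtheorem{exmp}{Example}
\theoremstyle{remark}
\newtheorem{req}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cD}{\mathcal D}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
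\DeclareMathOperator{\re}{Re}

\title{\textbf{Global solvability of bi-invariant differential equations on semi-simple Lie groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A non-zero bi-invariant differential operator on a semi-simple Lie group $G$ is always locally solvable, but it need not be globally solvable.
We determine the globally solvable operators, and the globally solvable matrices of such operators, for every connected $G$ with finite center.
Surjectivity on smooth functions, the existence of a fundamental solution, and solvability near a maximal compact subgroup are all equivalent to one explicit Diophantine condition.
It involves only those series of tempered representations whose parameter is at least logarithmically far from the non-compact walls.
The proof rests on a quantitative form of Delorme's intertwining conditions and on test functions that concentrate on a single series.
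\end{abstract}

\tableofcontents

\section{Introduction}
Let $G$ be a connected semi-simple Lie group with finite center, $K\subset G$ a maximal compact subgroup, and $Z(\fg)$ the algebra of bi-invariant differential operators on $G$.
We ask for which $D\in Z(\fg)$ the equation $Du=h$ has a smooth solution on $G$ for every smooth $h$.

On $\R^n$, every non-zero operator with constant coefficients has this property, by the theorem of Malgrange and Ehrenpreis.
Helgason \cite{He} proved the same for invariant operators on $G/K$.
He also showed that non-zero elements of $Z(\fg)$ are locally solvable on $G$, which Duflo \cite{Du} extended to all Lie groups.
The global problem on $G$ is more delicate.
For compact groups it is governed by a Diophantine condition, due to Cerezo and Rouvi\`ere \cite{CR}.
Rauch and Wigner \cite{RW} proved that the Casimir operator of a non-compact group is globally solvable.
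Rouvi\`ere \cite{Ro} studied groups with one conjugacy class of Cartan subgroups. These include the complex groups, on which the imaginary part of the Casimir operator is not globally solvable.
For general $G$, Benabdallah and Rouvi\`ere \cite{BR} found a sufficient condition: on every Cartan subgroup, the image of $D$ under the Harish-Chandra isomorphism should have a fundamental solution.
Their work was extended by Ames \cite{Am} and by Bouaziz and Kamoun \cite{BK}.
That condition is not necessary, since the Casimir operator of $\SL(2,\R)$ violates it. To our knowledge, no general characterization was known.

In this article we give such a characterization (Thm.~\ref{thm:main}).
Let $P=MAN$ run through the cuspidal parabolic subgroups and $\delta$ through the discrete series of $M$.
Let $\Lambda_\delta$ be the Harish-Chandra parameter, and let $d(\delta)$ be the minimum of $|\ip{\Lambda_\delta}{\beta}|$ over the non-compact roots $\beta$ of $M$.
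On the representations induced from $\delta$, the operator $D$ acts by a polynomial in the continuous parameter. Write $|D|_\delta$ for the norm of this polynomial.
Then $DC^\infty(G)=C^\infty(G)$ if and only if, for some $R>0$,
\[
|D|_\delta\geq(2+|\Lambda_\delta|)^{-R}
\qquad\text{whenever}\qquad
d(\delta)\geq R\log(2+|\Lambda_\delta|).
\]
Closer to the non-compact walls, no condition is imposed.
The same criterion decides whether $D$ has a fundamental solution, and whether $Du=h$ can always be solved in some neighborhood of $K$.
Thus every obstruction to global solvability is already present arbitrarily close to $K$.
The theorem also decides the surjectivity of matrices over $Z(\fg)$. Systems with non-trivial integrability conditions are not treated.

Our starting point is the work of Olbrich and Palmirotta \cite{OP1,OP2}, who made the intertwining conditions in the Paley-Wiener theorem of Arthur \cite{Ar} and Delorme \cite{De} explicit in low rank, in order to solve invariant systems on $G/K$ \cite{OP3}.
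One of the conditions they single out comes from embedding discrete series into principal series.
For a fixed vector bundle over $G/K$, only finitely many $\delta$ occur.
On $G$ all of them occur at once, and the condition has to be used with estimates that are uniform in $\delta$.

Section~\ref{sect:prel} contains the notation, the main theorem and the Paley-Wiener theorem.
In Section~\ref{sect:est} we show that the Fourier transform of a test function on the series of $\delta$ is controlled by its transform on a more continuous series, with a loss exponential in $d(\delta)$.
Hence the series near the walls can be discarded (Thm.~\ref{thm:regular}).
In Section~\ref{sect:test} we show that series far from the walls carry test functions with support arbitrarily close to $K$ (Thm.~\ref{thm:isolate}).
Spectral multipliers have been used to isolate representations before, see \cite{BLZZ} for Schwartz functions and \cite{BHMM} for $\mathbf{GL}(n)$.
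Here we need compact support together with errors that are smaller than any power of the parameter.
In Section~\ref{sect:proof} we deduce the main theorem.
The functional analysis used there is classical \cite{Tr}, and the use of logarithmic strips follows Ehrenpreis \cite{Eh}.
Section~\ref{sect:ex} gives examples.
In particular, all non-zero elements of $Z(\fg)$ are globally solvable exactly when $\fg$ is $\mathfrak{sl}(2,\R)$ or $\mathfrak{sl}(3,\R)$.

\section{Bi-invariant operators and intertwining conditions}\label{sect:prel}
Let $G\neq\{e\}$ be a connected semi-simple Lie group with finite center. Compact factors are allowed.
Let $\fg=\fk\oplus\fp$ be the Cartan decomposition.
We extend the Cartan involution $\theta$ linearly, and the Killing form $\ip{\cdot}{\cdot}$ bilinearly, to $\fg_\C$.
The form is positive definite on $i\fk\oplus\fp$. We use it to regard roots, weights and induction parameters as vectors.
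Let $U$ be the compact connected group of inner automorphisms of $\fg_\C$ with Lie algebra $\fk\oplus i\fp$.
For $r>0$ put $B_r=K\exp\{X\in\fp:|X|\le r\}$, and let $C^\infty_r(G)$ be the space of smooth functions supported in $B_r$.
A function is called $K$-finite if it is $K$-finite on both sides.
The letter $C$ denotes constants that may change from line to line.

\medskip\noindent\textbf{Cuspidal data.}
Fix a minimal parabolic subgroup $P_0=M_0A_0N_0$.
Let $\cD$ be the set of pairs $(P,\delta)$, where $P=MAN\supset P_0$ is a parabolic subgroup, possibly $G$, and $\delta$ is a discrete series representation of $M$.
We often write $\delta$ for the pair.
For each $P$ that occurs, fix a Cartan subalgebra $\ft\subset\fk\cap\fm$ of $\fm$ and put $\fh_P=i\ft\oplus\fa$.
These Euclidean spaces are conjugate under $U$.
We denote by $\Sigma\subset\fh_P$ the root system of $\fg_\C$ and by $W$ its Weyl group.
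A root of $\fm$ is called non-compact if its root space lies in $\fp_\C$.

For $\nu\in\fa_\C$, let $\pi_{\delta,\nu}$ be the representation obtained from $\delta\otimes e^\nu$ by normalized induction, realized on a Hilbert space in the compact picture.
It is unitary for $\nu\in i\fa$.
Put $K_M=K\cap M$, and denote identity components by a superscript $0$.
The restriction of $\delta$ to $M^0$ is a finite sum of discrete series representations, which are conjugate under $K_M$.
Let $\Lambda_\delta\in i\ft$ be the Harish-Chandra parameter of one of them.
It is regular for $\fm$, and $2\Lambda_\delta$ is a weight of the torus $\exp\ft$.
Call a root $\beta$ of $\fm$ \emph{$\delta$-positive} if $\ip{\Lambda_\delta}{\beta}>0$.
Let $\rho_c$ and $\rho_n$ be the half sums of the compact and of the non-compact $\delta$-positive roots.
The description of the $K$-types of the discrete series (\cite{AS}, \cite[Thm.~9.20]{Kn}) and Frobenius reciprocity give the following.
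\begin{itemize}
\item[(K)] The representation $\delta$ contains the $K_M^0$-type of highest weight $\Lambda_\delta+\rho_n-\rho_c$.
Every $K$-type of $\pi_{\delta,\nu}$ has a $\ft$-weight that equals $\Lambda_\delta+\rho_n-\rho_c$ plus a sum of $\delta$-positive roots.
\end{itemize}

\begin{defn}[Regular data]
For $(P,\delta)\in\cD$ put $[\delta]=2+|\Lambda_\delta|$ and
\[
d(\delta)=\min\{|\ip{\Lambda_\delta}{\beta}|:\beta\text{ a non-compact root of }\fm\}.
\]
The minimum of the empty set is $\infty$, so $d(\delta)=\infty$ exactly if $P=P_0$. For $R>0$ put
\[
\cD_R=\{\delta\in\cD: d(\delta)\geq R\log[\delta]\}.
\]
\end{defn}

\noindent\textbf{The solvability criterion.}
By the theorems of Harish-Chandra and Chevalley, each $D\in Z(\fg)$ corresponds to an invariant polynomial $\gamma(D)$ on $\fg_\C$, or equivalently to a $W$-invariant polynomial on $\fh_P$, such that $D$ acts on $\pi_{\delta,\nu}$ by $\gamma(D)(\Lambda_\delta+\nu)$.
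If $D^t$ is the transpose with respect to Haar measure, then
\begin{equation}\label{eq:symbol}
\pi_{\delta,\nu}(D^tf)=\gamma(D)(\Lambda_\delta+\nu)\,\pi_{\delta,\nu}(f),\qquad f\in C_c^\infty(G).
\end{equation}

\begin{defn}[Size of an operator on a series]
For $D\in Z(\fg)$ and $(P,\delta)\in\cD$ put
\[
|D|_\delta=\max\{|\gamma(D)(\Lambda_\delta+\nu)|:\nu\in\fa_\C,\ |\nu|\le1\}.
\]
For a $p\times q$-matrix $D$ over $Z(\fg)$ put $|D|_\delta=\max_I|D_I|_\delta$, where $D_I$ runs through the $p\times p$-minors of $D$. If $q<p$, this is $0$.
\end{defn}

None of these quantities depends on the choice of $\Lambda_\delta$. Let $\varepsilon_e$ be the Dirac distribution at $e$.

\begin{thm}[Global solvability]\label{thm:main}
For a $p\times q$-matrix $D$ over $Z(\fg)$, the following are equivalent.
\begin{itemize}
\item[(a)] $D:C^\infty(G)^q\to C^\infty(G)^p$ is surjective.
\item[(b)] There is a $q\times p$-matrix $E$ of distributions on $G$ with $DE=\varepsilon_e\,\mathrm{Id}_p$.
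\item[(c)] For every $h\in C^\infty(G)^p$, the equation $Du=h$ has a distributional solution in some neighborhood of $K$.
\item[(d)] There is $R>0$ such that $|D|_\delta\geq[\delta]^{-R}$ for all $\delta\in\cD_R$.
\end{itemize}
\end{thm}

\noindent\textbf{The Paley-Wiener theorem.}
Consider families $\phi(\sigma,\nu)$ of operators on the spaces of the $\pi_{\sigma,\nu}$, $\sigma\in\widehat M_0$, that are holomorphic in $\nu\in\fa_{0,\C}$.
Such a family acts on every finite direct sum of derived principal series, that is, of spaces of finite order jets in $\nu$.
\emph{Delorme's intertwining condition} requires that it preserve all closed invariant subspaces of these sums \cite[Def.~2]{OP2}.
The condition does not refer to supports, and each instance of it involves only finitely many derivatives of $\phi$ at finitely many points.

\begin{thm}[Paley-Wiener theorem, \cite{Ar,De}, see also \cite{BS}]\label{thm:PW}
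For $r>0$, the map $f\mapsto(\pi_{\sigma,\nu}(f))$ is a bijection from the $K$-finite functions in $C_r^\infty(G)$ onto the $K\times K$-finite holomorphic families $\phi$ that satisfy Delorme's intertwining condition and
\[
\|\phi(\sigma,\nu)\|\le C_k(1+|\nu|)^{-k}e^{r|\re\nu|}\qquad\text{for all }k\in\N_0 .
\]
\end{thm}

We also need the classical division estimate.

\begin{lem}[Division, cf.\ {\cite[Sect.~7.3]{Ho}}]\label{lem:div}
Let $Q$ be a polynomial of degree at most $l$ on $\fa_\C$, and let $F$ be an entire function with values in a Banach space. Then
\[
\|F(\nu)\|\,\max_{|\zeta|\le1}|Q(\zeta)|\le C_l(1+|\nu|)^l\max_{|\zeta|\le1}\|(QF)(\nu+\zeta)\|.
\]
\end{lem}
\begin{proof}
Let $\zeta_0$ maximize $|Q(\nu+\zeta)|$ on the unit ball.
Then $\max_{|\zeta|\le1}|Q(\zeta)|\le C(1+|\nu|)^l|Q(\nu+\zeta_0)|$.
The polynomial $t\mapsto Q(\nu+t\zeta_0)$ has degree at most $l$, so its modulus is at least $c_l|Q(\nu+\zeta_0)|$ on some circle $|t|=t_0\le1$, where $c_l>0$.
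Apply the maximum principle to $F(\nu+t\zeta_0)$ inside this circle.
\end{proof}

The following two consequences are known. For the first see \cite[Thm.~2]{DF}, and for convexity results like the second see \cite{DW,BSc}.
We write $\mathrm{pr}_\mu$ for the projection onto the $K$-type $\mu$.
A $W$-invariant function on $\fh_{P,\C}$ is transported by $U$ to every $\fh_{P',\C}$ without ambiguity.

\begin{cor}\label{cor:PW}
Let $r>0$.
\begin{itemize}
\item[(a)] Let $\mu\in\widehat K$, and let $m$ be a $W$-invariant entire function on $\fh_{P,\C}$ with $|m(\lambda)|\le C_k(1+|\lambda|)^{-k}e^{r|\re\lambda|}$ for all $k$.
Then there is a $K$-finite $f\in C_r^\infty(G)$ with $\pi_{\delta,\nu}(f)=m(\Lambda_\delta+\nu)\,\mathrm{pr}_\mu$ for all $\delta\in\cD$ and all $\nu$.
\item[(b)] Let $D_1,\dots,D_l\in Z(\fg)$ satisfy $\max_i|D_i|_\sigma>0$ for all $\sigma\in\widehat M_0$.
If $f\in C_c^\infty(G)$ and all $D_i^tf$ are supported in $B_r$, then so is $f$.
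\end{itemize}
\end{cor}
\begin{proof}
(a) At finitely many given points, $m$ agrees to any given order with some $\gamma(D)$, by interpolation and averaging over $W$.
The operator $\pi_{\sigma,\nu}(D)\,\mathrm{pr}_\mu$ satisfies the intertwining condition. Hence so does $m(\Lambda_\sigma+\nu)\,\mathrm{pr}_\mu$, and Thm.~\ref{thm:PW} provides $f$.
The formula extends to all $\delta$, because every $\pi_{\delta,\nu}$ embeds infinitesimally into a minimal principal series representation.

(b) The hypothesis passes to the $K\times K$-isotypic components of $f$, so we may assume that $f$ is $K$-finite.
By \eqref{eq:symbol} and Lem.~\ref{lem:div}, its Fourier transform satisfies the growth condition of Thm.~\ref{thm:PW} for the radius $r$.
It is therefore the transform of a function in $C_r^\infty(G)$, and this function is $f$ by injectivity.
\end{proof}

\section{Intertwining conditions with estimates}\label{sect:est}
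For $f\in C_c^\infty(G)$, $\delta\in\cD$ and $s\ge0$ put
\[
\|f\|_{\delta,s}=\sup_{|\re\nu|\le s}\|\pi_{\delta,\nu}(f)\|,\qquad
\|f\|_\delta=\|f\|_{\delta,0},\qquad
\|f\|_*=\sup_{\delta\in\cD}\|f\|_\delta ,
\]
where operators carry the operator norm.
Let $\Delta=-\sum X_i^2$ be the left-invariant elliptic operator given by a basis of $\fg$ that is orthonormal for $-\ip{\cdot}{\theta\,\cdot}$.
It equals $2\Omega_K-\Omega$, where $\Omega$ is the Casimir operator of $G$ and $\Omega_K\geq0$ is that of $K$.
Hence it acts on the $K$-type $\mu$ of $\pi_{\delta,\nu}$ by the scalar
\begin{equation}\label{eq:Delta}
2\mu(\Omega_K)-\ip{\Lambda_\delta+\nu}{\Lambda_\delta+\nu}+c_G ,
\end{equation}
where $c_G$ depends only on $G$.

\begin{lem}\label{lem:norms}
\begin{itemize}
\item[(a)] For $f\in C_r^\infty(G)$ we have $\|f\|_{\delta,s}\le e^{rs}\|f\|_\delta\le e^{rs}\|f\|_{L^1}$.
\item[(b)] For every $b\ge0$ there is $c>0$ such that, for all $f\in C_c^\infty(G)$, $k\in\N_0$, $\delta\in\cD$ and $|\re\nu|\le b\log[\delta]$,
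\[
\|\pi_{\delta,\nu}(f)\|\le([\delta]+|\nu|)^{-k}\,\|\pi_{\delta,\nu}((\Delta+c)^kf)\|.
\]
\item[(c)] The seminorms $\|\Delta^kf\|_*$, $k\in\N_0$, define the topology of each $C_r^\infty(G)$.
There are $C$ and $k_0$ with $|f(e)|\le C\sum_{k\le k_0}\|\Delta^kf\|_*$ for all $f\in C_c^\infty(G)$.
\end{itemize}
\end{lem}
\begin{proof}
(a) For $g\in B_r$ and $k\in K$, the logarithm of the $A$-component of $g^{-1}k$ has length at most $r$.
Therefore $\|\pi_{\delta,\nu}(g)\|\le e^{r|\re\nu|}$ and $\|\pi_{\delta,\nu}(f)\|\le e^{r|\re\nu|}\|f\|_{L^1}$.
The Phragm\'en-Lindel\"of principle allows us to replace $\|f\|_{L^1}$ by the supremum over $i\fa$.

(b) By (K), $\mu$ has a weight of length at least $|\Lambda_\delta|-C$, and $\mu(\Omega_K)$ is at least the square of this length.
So the real part of \eqref{eq:Delta} is at least $\frac12|\Lambda_\delta|^2+|\nu|^2-2|\re\nu|^2-C$.
After adding a large $c$, it is at least $[\delta]+|\nu|$ in the given region.
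Now use $\pi_{\delta,\nu}(\Delta f)=\pi_{\delta,\nu}(f)\pi_{\delta,\nu}(\Delta)$.

(c) Harish-Chandra's Plancherel theorem gives $\|f*g\|_{L^2}\le\|f\|_*\|g\|_{L^2}$.
For $2l>\dim G$, a parametrix provides $g_1,g_2\in C_c(G)$ with $f=(\Delta^lf)*g_1+f*g_2$ for all $f$. Hence
\[
\|f\|_{L^2}\le C(\|\Delta^lf\|_*+\|f\|_*),\qquad |f(e)|\le C(\|\Delta^lf\|_{L^2}+\|f\|_{L^2}).
\]
Together with (a) and elliptic regularity, this proves both statements.
\end{proof}

Next we embed the series of $\delta$ into a more continuous series, at a distance from the unitary axis that is controlled by $d(\delta)$.
We recall three facts about the group $M$ of a parabolic subgroup $P\supset P_0$. All embeddings are embeddings of Harish-Chandra modules.
Let $\rho\in\fa_0\cap\fm$ be the half sum of the positive restricted roots of $M$, with multiplicities, and let $(H_\alpha)$ be the basis of $\fa_0\cap\fm$ dual to the simple restricted roots.
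An \emph{exponent} of an irreducible representation $\omega$ of $M$ is a vector $\lambda\in(\fa_0\cap\fm)_\C$ such that $\omega$ embeds into $\mathrm{Ind}_{P_0\cap M}^M(\sigma\otimes e^\lambda)$ for some $\sigma\in\widehat M_0$.
For $\kappa\ge0$, we say that $\omega$ has \emph{decay} $\kappa$ if its $K_M$-finite matrix coefficients are bounded by a polynomial in $|X|$ times $e^{-(1+\kappa)\ip{\rho}{X}}$ at $\exp X$, for $X$ in the closed positive chamber.
\begin{itemize}
\item[(E1)] (Casselman, \cite[Sect.~8]{CM}.) Every irreducible $\omega$ has an exponent. It has decay $\kappa$ if and only if $\re\ip{\lambda}{H_\alpha}\ge\kappa\ip{\rho}{H_\alpha}$ for all exponents $\lambda$ and all $\alpha$. Discrete series representations have decay $0$.
\item[(E2)] (Trombi and Varadarajan \cite{TV}; for finite center see \cite{HM}.) There is $c>0$ such that a discrete series representation $\delta$ with decay $\kappa$ satisfies $d(\delta)\ge c\kappa$.
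\item[(E3)] (Langlands, \cite[Sects.~5.2, 5.4]{Wa}.) Every irreducible $\omega$ embeds into $\mathrm{Ind}_{P'\cap M}^M(\delta'\otimes e^{-\zeta})$ for some $(P',\delta')\in\cD$ with $P'\subset P$ and some $\zeta\in(\fa'\cap\fm)_\C$ whose real part lies in the closed positive chamber of $M$.
\end{itemize}
The references state (E2) for connected semi-simple groups. It follows for $M$ by restriction to the derived group of $M^0$.

\begin{prop}\label{prop:embed}
There is $C_1>0$ with the following property.
For every $(P,\delta)\in\cD$ with $P\ne P_0$, there are $(P',\delta')\in\cD$ with $P'\subsetneq P$ and $\eta\in\fa'\cap\fm$ such that $\pi_{\delta,\nu}$ embeds into $\pi_{\delta',\nu+\eta}$ for all $\nu\in\fa_\C$, and
\[
|\eta|\le C_1d(\delta),\qquad |\Lambda_\delta|^2=|\Lambda_{\delta'}|^2+|\eta|^2 .
\]
\end{prop}
\begin{proof}
By (E2), $\delta$ does not have decay $2d(\delta)/c$.
By (E1), there are an exponent $\lambda$ of $\delta$ and a simple root $\alpha$ with
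\[
0\le\re\ip{\lambda}{H_\alpha}\le Cd(\delta).
\]
Let $P_\alpha\subsetneq P$ be the parabolic subgroup containing $P_0$ with split component $\fa\oplus\R H_\alpha$, and let $\lambda_\alpha$ be the orthogonal projection of $\lambda$ to $\C H_\alpha$.
By induction in stages and exactness of induction, $\delta$ embeds into $\mathrm{Ind}_{P_\alpha\cap M}^M(\omega\otimes e^{\lambda_\alpha})$ for some irreducible representation $\omega$ of $M_\alpha$.
Applying (E3) to $\omega$, we obtain
\[
\delta\hookrightarrow\mathrm{Ind}_{P'\cap M}^M(\delta'\otimes e^{\eta}),\qquad \eta=\lambda_\alpha-\zeta,
\]
where $P'\subset P_\alpha$, $\ip{\zeta}{H_\alpha}=0$, and $\ip{\re\zeta}{\beta}\ge0$ for all simple roots $\beta\neq\alpha$ of $M$.

Adding an exponent of $\delta'$ to $\eta$ gives another exponent $\lambda'$ of $\delta$, and $\lambda'-\eta$ is orthogonal to $\fa'$.
By (E1), $\re\lambda'=\sum c_\beta\beta$ with all $c_\beta\ge0$. Moreover $c_\alpha=\re\ip{\lambda}{H_\alpha}$. Hence
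\[
-|\re\zeta|^2=\ip{\re\lambda'}{\re\zeta}\ge c_\alpha\ip{\alpha}{\re\zeta}\ge-c_\alpha|\alpha|\,|\re\zeta| .
\]
This gives $|\re\zeta|\le Cd(\delta)$, and so $|\re\eta|\le C_1d(\delta)$.
Comparison of infinitesimal characters shows that $\Lambda_{\delta'}+\eta$ is conjugate to $\Lambda_\delta$ under $U$.
Thus $\eta$ is real and the lengths are as stated.
Induction to $G$ completes the proof.
\end{proof}

The embedding is not isometric, and we have no bound for its distortion.
Nevertheless the resulting intertwining condition implies a norm estimate, because the norm of a positive operator is its spectral radius.

\begin{lem}\label{lem:radius}
Let $\nu\in i\fa$ and $\eta\in\fa'\supset\fa$. If $\pi_{\delta,\nu}$ embeds into $\pi_{\delta',\nu+\eta}$, then
\[
\|\pi_{\delta,\nu}(f)\|^2\le\|\pi_{\delta',\nu+\eta}(f)\|\,\|\pi_{\delta',\nu-\eta}(f)\|,\qquad f\in C_c^\infty(G).
\]
\end{lem}
\begin{proof}
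By density we may assume that $f$ is $K$-finite. Put $f^*(g)=\overline{f(g^{-1})}$.
The operator $\pi_{\delta,\nu}(f^**f)$ is positive of finite rank, and it has a $K$-finite eigenvector with eigenvalue $\|\pi_{\delta,\nu}(f)\|^2$.
The embedding intertwines the action of $K$-finite test functions, since $K$-finite matrix coefficients depend only on the Harish-Chandra module.
So the same number is an eigenvalue of $\pi_{\delta',\nu+\eta}(f^*)\,\pi_{\delta',\nu+\eta}(f)$.
Finally, $\pi_{\delta',\nu+\eta}(f^*)$ is the adjoint of $\pi_{\delta',\nu-\eta}(f)$.
\end{proof}

\begin{thm}[The regular series suffice]\label{thm:regular}
For every $R>0$ there is $b>0$ such that
\[
\|f\|_*\le\sup_{\delta\in\cD_R}\|f\|_{\delta,\,b\log[\delta]}\qquad\text{for all }f\in C_c^\infty(G).
\]
\end{thm}
\begin{proof}
Start with any $\delta\in\cD$, and apply Prop.~\ref{prop:embed} as long as the datum at hand is not in $\cD_R$.
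All data for $P_0$ belong to $\cD_R$, so this stops after at most $\dim\fa_0$ steps.
The quantity $[\,\cdot\,]$ does not increase, and the successive shifts are mutually orthogonal.
We obtain $\delta'\in\cD_R$ and $\eta\in\fa'$ such that $\pi_{\delta,\nu}$ embeds into $\pi_{\delta',\nu+\eta}$ for all $\nu$, and
\[
|\eta|\le b_0\log[\delta],\qquad [\delta]\le[\delta']+|\eta|,\qquad\text{where } b_0=C_1R\dim\fa_0 .
\]
These inequalities imply $[\delta]\le C[\delta']$. Hence $|\eta|\le b\log[\delta']$, with $b$ depending only on $R$ and $G$.
Lem.~\ref{lem:radius} now gives $\|f\|_\delta\le\|f\|_{\delta',\,b\log[\delta']}$.
\end{proof}

\section{Test functions concentrated on one series}\label{sect:test}
Far from the walls, a series is not controlled by the more continuous ones. The simplest case shows why.

\begin{exmp}\label{ex:sl2}
Let $G=\SL(2,\R)$, and let $\delta_{\pm k}$, $k\in\N$, be the discrete series representation with lowest $K$-type $\pm(k+1)$.
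Let $m$ be the Laplace transform of an even test function on $\fh_P\cong\R$ that is non-negative, non-zero and supported in $[-r,r]$.
Cor.~\ref{cor:PW}(a), applied to $m/m(\Lambda_{\delta_k})$ and to the $K$-type $k+1$, gives $f_k\in C_r^\infty(G)$.
Then $\|\delta_k(f_k)\|=1$. On the other hand, $m(\Lambda_{\delta_k})$ grows exponentially in $k$, so the transform of $f_k$ on the principal series is exponentially small.
\end{exmp}

In general we must also remove the neighboring series, and we must allow parameters close to the walls that do not enter $d(\delta)$.
Fix $P$, a sequence $(P,\delta_j)\in\cD$, and integers $L_j\to\infty$ with
\begin{equation}\label{eq:scale}
\log[\delta_j]\le L_j,\qquad d(\delta_j)/L_j\longrightarrow\infty .
\end{equation}

\begin{defn}
A sequence of numbers is \emph{moderate} if it is $O(e^{kL_j})$ for some $k$, and \emph{negligible} if it is $O(e^{-kL_j})$ for all $k$.
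A sequence in $C_r^\infty(G)$ is moderate, or negligible, if this holds for its values under each continuous seminorm.
A vector $\nu_0\in\fa$ is \emph{generic} if every sum $\beta+\beta'$ of two roots that is orthogonal to $\nu_0$ is orthogonal to $\fa$.
\end{defn}

The generic vectors form a dense open subset of $\fa$.

\begin{thm}[Concentration]\label{thm:isolate}
Assume \eqref{eq:scale}. Let $r>0$ and let $\nu_0\in\fa$ be generic.
After passing to a subsequence, there is a moderate sequence $f_j\in C_r^\infty(G)$ with the following properties.
\begin{itemize}
\item[(i)] $\|\pi_{\delta_j,i\nu_0}(f_j)\|\ge\frac12$.
\item[(ii)] If $D\in Z(\fg)$ and $|D|_{\delta_j}$ is negligible, then $D^tf_j$ is negligible.
\item[(iii)] If $P\ne P_0$, then $\sup_{\sigma\in\widehat M_0}\|\Delta^kf_j\|_\sigma$ is negligible for every $k$.
\end{itemize}
\end{thm}

For the proof we first locate the tempered spectrum of a suitable $K$-type. Write $\fh=\fh_P$.

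\begin{defn}[Planes]
Let $(P',\delta')\in\cD$, and let $u\in U$ satisfy $u\fh_{P'}=\fh$. Put $\xi=u\Lambda_{\delta'}$ and $\fb=u\fa'$.
We call $\xi+i\fb\subset\fh_\C$ a \emph{plane}.
It is a \emph{plane of the $K$-type $\mu$} if it arises from a datum $\delta'$ such that $\mu$ occurs in $\pi_{\delta',0}$.
\end{defn}

The set of planes of $\mu$ is stable under $W$.
The involution $\vartheta=u\theta u^{-1}$ of $\fh$ permutes $\Sigma$. It is $-1$ on $\fb$ and $+1$ on $\fb^\perp$, and $\xi\in\fb^\perp$.
Thus $\fb^\perp$ is spanned by the vectors $\beta+\vartheta\beta$, $\beta\in\Sigma$.
The torus $\exp\ft'$ acts on $\fg$ with finite kernel, so a fixed multiple of $\xi$ is an integral combination of these vectors.
Products of roots under the Killing form are rational. Hence there is $\ell\in\N$ with
\begin{equation}\label{eq:int}
\ell\ip{\xi}{\beta}\in\Z\qquad\text{for all planes }\xi+i\fb\text{ and all }\beta\in\Sigma .
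\end{equation}

\begin{lem}\label{lem:Y}
Let $\xi+i\fb$ be a plane and $s>0$. Let $Y$ be the sum of the roots in
\[
\Psi(\xi,s)=\{\beta\in\Sigma:\ip{\xi}{\beta}>s\}.
\]
Then $Y\perp\fb$. If $\alpha\in\Sigma$ and $\ip{\xi}{\alpha}\ge0$, then $\ip{Y}{\alpha}\ge0$, with strict inequality for $\alpha\in\Psi(\xi,s)$.
\end{lem}
\begin{proof}
The involution $\vartheta$ preserves $\Psi=\Psi(\xi,s)$, so it fixes $Y$.
The reflection in $\alpha$ maps $\{\beta\in\Psi:\ip{\beta}{\alpha}<0\}$ injectively into $\{\beta\in\Psi:\ip{\beta}{\alpha}>0\}\setminus\{\alpha\}$, and it reverses the sign of $\ip{\beta}{\alpha}$.
\end{proof}

\begin{prop}\label{prop:Ktype}
There is $C_0>0$ with the following property.
For every $(P,\delta)\in\cD$, with $\Lambda=\Lambda_\delta$, there is a $K$-type $\mu$ of $\pi_{\delta,0}$ whose highest weight has length at most $|\Lambda|+C_0$, and all of whose planes $\xi+i\fb$ satisfy:
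\begin{itemize}
\item[(a)] the distance from $\xi$ to the convex hull of $W\Lambda$ is at most $C_0$;
\item[(b)] if $\dim\fb>\dim\fa$, then $d(\delta)\le C_0(1+|\xi-\Lambda|)$.
\end{itemize}
\end{prop}
\begin{proof}
\emph{Choice of $\mu$.}
Let $T_K$ be a maximal torus of $K$ containing $T=\exp\ft$.
The Killing form is rational on the weight lattice of $T_K$. So there is a positive integer whose product with any weight of $T$, regarded as a vector of $i\ft\subset i\ft_K$, is a weight of $T_K$.
The monoid of dominant weights of $K_M^0$ is finitely generated. We can therefore write
\[
\lambda:=\Lambda+\rho_n-\rho_c=\lambda_0+\lambda_1
\]
with dominant weights $\lambda_0,\lambda_1$ of $K_M^0$, where $\lambda_0$ lies in a fixed finite set and $\lambda_1$ is a weight of $T_K$.
Write $\tau_\lambda$ for the $K_M^0$-type of highest weight $\lambda$.

Let $V_1$ be the irreducible representation of $K$ with extremal weight $\lambda_1$.
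Its vector of weight $\lambda_1$ is killed by the root vectors of $\fk_\C$ for all roots $\beta$ with $\ip{\lambda_1}{\beta}\ge0$.
The positive root vectors of $K_M^0$ are sums of such root vectors, so $V_1$ contains $\tau_{\lambda_1}$.
By (K), some $K_M$-type $\tau$ of $\delta$ contains $\tau_\lambda$. Then $\tau\otimes V_1^*$ contains $\tau_{\lambda_0}$.
Only finitely many $K_M$-types contain one of the possible $\tau_{\lambda_0}$, and all of them occur in one fixed finite-dimensional representation $V_0$ of $K$.
Hence $\tau$ occurs in an irreducible constituent $\mu$ of $V_1\otimes V_0$.
This $K$-type occurs in $\pi_{\delta,0}$, and it has an extremal weight $\tilde\mu$ with $|\tilde\mu-\Lambda|\le C$.

Now let $\xi+i\fb$ be a plane of $\mu$, coming from $(P',\delta')$ and $u$. We claim that
\begin{equation}\label{eq:key}
\ip{\Lambda_{\delta'}}{X}\le\max_{k\in K}\ip{\Lambda}{kX}+C|X|
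\end{equation}
for all $X\in\fh_{P'}$ that are non-negative on the $\delta'$-positive roots. Here $kX=\mathrm{Ad}(k)X$.
None of the products involved depends on the $\fa'$-component of $X$, so we may assume $X\in i\ft'$.
The largest eigenvalue of $X$ on $\mu$ equals $\ip{\tilde\mu}{kX}$ for some $k\in K$. By (K) it is at least $\ip{\Lambda_{\delta'}}{X}-C|X|$. This proves \eqref{eq:key}.

\emph{Proof of (a).}
Let $H\in\fh$, and choose $w\in W$ such that $wH$ and $\xi$ lie in a common closed chamber.
Apply \eqref{eq:key} to $X=u^{-1}wH$. With Kostant's convexity theorem we get
\[
\ip{\xi}{H}\le\ip{\xi}{wH}\le\max_{v\in U}\ip{\Lambda}{vH}+C|H|=\max_{w'\in W}\ip{w'\Lambda}{H}+C|H| .
\]
Since $H$ is arbitrary, (a) follows.

\emph{Proof of (b).}
The statement is empty for $P=P_0$, so let $d(\delta)<\infty$.
There is an interval $(s-t,s+t)\subset(0,d(\delta))$, with $2t=d(\delta)/(|\Sigma|+1)$, that contains none of the numbers $\ip{\Lambda}{\beta}$, $\beta\in\Sigma$.
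Put $\epsilon=1+|\xi-\Lambda|$.
We assume that $t/\epsilon$ exceeds a large constant depending only on $G$, and we show that $\dim\fb\le\dim\fa$.

We have $\Psi:=\Psi(\Lambda,s)=\Psi(\xi,s)$. Let $Y$ be the sum of these roots.
By Lem.~\ref{lem:Y}, $Y\in i\ft$ and $Y':=u^{-1}Y\in i\ft'$, and \eqref{eq:key} applies to $Y'$.
Choose $k\in K$ that maximizes $\ip{\Lambda}{kY'}$. Then
\begin{equation}\label{eq:almost}
\ip{\Lambda}{kY'}\ge\ip{\xi}{Y}-C\ge\ip{\Lambda}{Y}-C\epsilon .
\end{equation}
By maximality, $[kY',\Lambda]\in\fk$ is orthogonal to $\fk$, hence zero.
So some element $v$ of the connected centralizer of $\Lambda$ in $U$ moves $kY'$ into $\fh$.
As $kY'$ is $U$-conjugate to $Y$, we have $vkY'=wY$ with $w\in W$.
If $w\Psi\ne\Psi$, then $\ip{\Lambda}{Y-wY}\ge2t$, which contradicts \eqref{eq:almost}. Thus $wY=Y$.
By Lem.~\ref{lem:Y}, every root orthogonal to $\Lambda$ is orthogonal to $Y$, so $v$ fixes $Y$.
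We conclude that $kY'=Y$.

Let $\mathfrak l$ be the centralizer of $Y$ in $\fg$. It is reductive and $\theta$-stable, and both $\fa$ and $k\fa'$ are abelian subspaces of $\mathfrak l\cap\fp$.
Every non-compact root of $\fm$ lies in $\pm\Psi$, because $s<d(\delta)$. By Lem.~\ref{lem:Y}, none of them is a root of $\mathfrak l$.
Hence $\fa$ is maximal abelian in $\mathfrak l\cap\fp$, and $\dim\fa'\le\dim\fa$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:isolate}]
We suppress the index $j$ and discard finitely many $j$ when necessary. Constants do not depend on $j$.
The notation $a\ll b$ means $b/a\to\infty$.
Put $\Lambda=\Lambda_\delta$, let $\mu$ be the $K$-type of Prop.~\ref{prop:Ktype}, and let $S=\Lambda+i\fa$. This is a plane of $\mu$.
We will construct an entire function that equals $1$ at $\Lambda+i\nu_0$ and is negligible on all the other planes of $\mu$.

\medskip\noindent\emph{Step 1: position of the planes.}
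After passing to a subsequence, $\Lambda$ is dominant for a fixed basis $\Pi=\Pi_0\cup\Pi_1$ of $\Sigma$, where $\ip{\Lambda}{\alpha}=O(L)$ for $\alpha\in\Pi_0$ and $\ip{\Lambda}{\alpha}\gg L$ for $\alpha\in\Pi_1$.
Let $\Psi$ be the set of positive roots outside the span of $\Pi_0$, and put $Y=\ell\sum_{\beta\in\Psi}\beta$.
Choose integers $n,n',s$, depending on $j$, with
\[
L\ll n\ll n'\ll s,\qquad s\ll\ip{\Lambda}{\beta}\quad\text{for all }\beta\in\Psi .
\]
Then $\Psi=\Psi(\xi,s)$ whenever $|\xi-\Lambda|\le n'$.
By Lem.~\ref{lem:Y}, $Y$ is dominant, orthogonal to $\fa$, and strictly positive on $\Pi_1$.
Fix also $Y_0\in\fh$ with $\ip{Y_0}{\alpha}\ge|\alpha|$ for all $\alpha\in\Pi$.

For a plane $\xi+i\fb$ of $\mu$ put $x=\xi-\Lambda$ and $t=-\ip{x}{Y}$. We claim that
\begin{align}
&\ip{x}{Y_0}\le C-|x|, \label{eq:p1}\\
&t\le0\ \Longrightarrow\ |x|\le C_2L, \label{eq:p2}\\
&|x|\le n'\ \Longrightarrow\ Y\perp\fb\ \text{ and }\ t\in\Z. \label{eq:p3}
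\end{align}
Statement \eqref{eq:p3} follows from Lem.~\ref{lem:Y} and \eqref{eq:int}.
For $w\in W$, the vector $\Lambda-w\Lambda$ is a non-negative combination of simple roots, so $|\Lambda-w\Lambda|\le\ip{\Lambda-w\Lambda}{Y_0}$.
Convexity and Prop.~\ref{prop:Ktype}(a) give \eqref{eq:p1}.

For \eqref{eq:p2}, write $\Lambda=\sum c_\alpha\omega_\alpha$ in terms of the fundamental weights. Then $c_\alpha\ge0$, and $c_\alpha=O(L)$ for $\alpha\in\Pi_0$.
Let $\alpha\in\Pi_1$ and $w\omega_\alpha\ne\omega_\alpha$.
Then $\omega_\alpha-w\omega_\alpha$ is a non-negative combination of simple roots, and $\alpha$ occurs in it because $\ip{\omega_\alpha-w\omega_\alpha}{\omega_\alpha}>0$.
So its product with $Y$ is positive.
As there are only finitely many $\alpha$ and $w$, we obtain
\[
|\Lambda-w\Lambda|\le C\ip{\Lambda-w\Lambda}{Y}+CL .
\]
Convexity and Prop.~\ref{prop:Ktype}(a) give $|x|\le Ct+C_2L$, and \eqref{eq:p2} follows.

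\medskip\noindent\emph{Step 2: the multiplier.}
For $\lambda\in\fh_\C$ write $z=\lambda-\Lambda-i\nu_0$. We need three kinds of factors.

Let $\mathcal E=\{\ell(\beta+\beta'):\beta,\beta'\in\Sigma\}$. The first factor is the polynomial
\[
Q(z)=\prod_{v\in\mathcal E}\ \prod_{k}\Big(1+\frac{\ip{z}{v}}{i\ip{\nu_0}{v}-k}\Big)\cdot
\prod_{w\in W,\ w\nu_0\ne\nu_0}\Big(1-\frac{\ip{z}{w\nu_0-\nu_0}}{i|w\nu_0-\nu_0|^2}\Big),
\]
where $k$ runs through the integers with $|k|\le C_2|v|L$ for which the denominator is not zero.
These denominators have modulus at least $c(1+|k|)$ with $c>0$. From $\log(1+y)\le\sqrt y$ we get
\begin{equation}\label{eq:Q}
Q(0)=1,\qquad |Q(z)|\le e^{C\sqrt{L|z|}} .
\end{equation}

The second factor is the entire function of one variable
\[
g(y)=\prod_{k=1}^n\Big(1-\frac yk\Big)\cdot\left(\frac{\sin(3\sqrt{y/n})}{3\sqrt{y/n}}\right)^{2n}.
\]
It vanishes at $1,\dots,n$. For an integer $y>n$ we have $|g(y)|\le(ey/n)^n(n/9y)^n\le e^{-n}$. Using also $|\sin\zeta|\le|\zeta|e^{|\zeta|}$, we obtain
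\begin{equation}\label{eq:g}
g(0)=1,\qquad |g(y)|\le e^{-n}\ \ (y=1,2,\dots),\qquad |g(y)|\le e^{8\sqrt{n|y|}}\ \ (y\in\C).
\end{equation}

For the third factor, choose $\epsilon>0$ with $\epsilon(2+3|Y_0|)\le r$.
Take a non-negative function on $\fh$ of Gevrey class $5/4$, with integral $1$ and with support in the ball of radius $\epsilon$.
Its Laplace transform $\Phi$ satisfies $\Phi(0)=1$, $|\Phi(z)|\le e^{\epsilon|\re z|}$ and $|\Phi(z)|\le Ce^{\epsilon|\re z|-|z|^{2/3}}$.
For $l\in\N$ put $\Phi_l(z)=\Phi(z/l)^l$.
Since $a\sqrt y-y^{2/3}$ is bounded above for $y\geq0$, we have for every $a>0$
\begin{equation}\label{eq:Phi}
|\Phi_l(z)|\le e^{\epsilon|\re z|},\qquad e^{a\sqrt{l|z|}}\,|\Phi_l(z)|\le e^{C_al+\epsilon|\re z|}.
\end{equation}
Now define
\[
m(\lambda)=Q(z)\,\Phi_L(z)\cdot g(-\ip{z}{Y})\,\Phi_n(z)\cdot e^{3\epsilon\ip{z}{Y_0}} .
\]
Then $m(\Lambda+i\nu_0)=1$. For each $j$, the function $m$ satisfies the growth condition of Cor.~\ref{cor:PW}(a), by \eqref{eq:Q}--\eqref{eq:Phi}.

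\medskip\noindent\emph{Step 3: estimates on the planes.}
We show that, for every $k\in\N_0$,
\begin{equation}\label{eq:m}
(1+|z|)^k|m(\lambda)|\le
\begin{cases}
e^{C_kL}&\text{on }S,\\
e^{C_kL-n}&\text{on every other plane of }\mu .
\end{cases}
\end{equation}
On a plane $\xi+i\fb$ of $\mu$ we have $\re z=x$. So \eqref{eq:p1}, \eqref{eq:Q} and \eqref{eq:Phi} give
\[
(1+|z|)^k|m(\lambda)|\le e^{C_kL-2\epsilon|x|}\,|g(-\ip{z}{Y})\,\Phi_n(z)| .
\]
If $|x|>n'$, then by \eqref{eq:g} and \eqref{eq:Phi} this is at most $e^{C_kL+Cn-\epsilon n'}\le e^{C_kL-n}$.

Let $|x|\le n'$. By \eqref{eq:p3}, $-\ip{z}{Y}$ equals the integer $t$ on the whole plane.
On $S$ we have $t=0$, which gives the first line of \eqref{eq:m}. If $t\ge1$, then $|g(t)|\le e^{-n}$ gives the second line.

It remains to show that, if $t\le0$ and $Q$ does not vanish identically on the plane, then the plane is $S$.
Let $v\in\mathcal E\cap\fb^\perp$.
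On the plane, $\ip{z}{v}+i\ip{\nu_0}{v}$ equals $\ip{x}{v}$. By \eqref{eq:int} and \eqref{eq:p2}, this is an integer of modulus at most $C_2|v|L$.
The corresponding factor would vanish on the plane, so it must be absent from $Q$. This means $\ip{x}{v}=\ip{\nu_0}{v}=0$.
These vectors $v$ span $\fb^\perp$, and $\nu_0$ is generic. Hence $x\in\fb$ and $\fa\subset\fb$.
Since $|x|\le C_2L\ll d(\delta)$, Prop.~\ref{prop:Ktype}(b) forces $\fb=\fa$.
Both $\xi$ and $\Lambda$ are then orthogonal to $\fb$, so $x=0$. This proves \eqref{eq:m}.

\medskip\noindent\emph{Step 4: the test functions.}
Let $f\in C_r^\infty(G)$ be given by Cor.~\ref{cor:PW}(a) for $\mu$ and $\tilde m(\lambda)=\sum_{w\in W}m(w\lambda)$.
By \eqref{eq:symbol}, \eqref{eq:Delta} and $|\Lambda|\le e^L$, we have for $D\in Z(\fg)$, $k\in\N_0$ and $\delta'\in\cD$
\[
\|\Delta^kD^tf\|_{\delta'}\le Ce^{2kL}\sup\,(1+|z|)^{2k}|\gamma(D)(\lambda)\,m(\lambda)| .
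\]
The supremum is over the planes coming from $\delta'$, and the left side is zero unless $\mu$ occurs in $\pi_{\delta',0}$.
Let $l$ be the degree of $\gamma(D)$.
Then $|\gamma(D)(\lambda)|\le Ce^{lL}(1+|z|)^l$ everywhere, and $|\gamma(D)(\lambda)|\le C|D|_\delta(1+|z|)^l$ on $S$.
By \eqref{eq:m},
\[
\|\Delta^kD^tf\|_*\le e^{C_{k,D}L}\,(|D|_\delta+e^{-n}).
\]
By Lem.~\ref{lem:norms}(c) and $n\gg L$, this proves (ii). For $D=1$ it shows that the sequence is moderate.
If $P\ne P_0$, the planes coming from $\widehat M_0$ have larger dimension than $S$, and (iii) follows in the same way.

For (i), consider the terms of $\tilde m(\Lambda+i\nu_0)$. The point $w(\Lambda+i\nu_0)$ lies on the plane $wS$ of $\mu$.
If $wS\ne S$, the term is negligible.
If $wS=S$, then $w\Lambda=\Lambda$ and $z=i(w\nu_0-\nu_0)$. The term is then $1$ if $w\nu_0=\nu_0$, and otherwise it is $0$ by the last product in $Q$.
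Hence $|\tilde m(\Lambda+i\nu_0)|\ge\frac12$ for large $j$.
\end{proof}

Together, Thms.~\ref{thm:regular} and~\ref{thm:isolate} also show which growth conditions are needed in the Paley-Wiener theorem without $K$-finiteness.

\begin{cor}\label{cor:top}
For all $r,R>0$, the seminorms $\sup_{\delta\in\cD_R}\|\Delta^kf\|_\delta$, $k\in\N_0$, define the topology of $C_r^\infty(G)$.
One can replace $\cD_R$ by $\widehat M_0$ if and only if $G$ has a single conjugacy class of Cartan subgroups.
\end{cor}
\begin{proof}
By Thm.~\ref{thm:regular} and Lem.~\ref{lem:norms}(a),(b), we have $\|f\|_*\le\sup_{\delta\in\cD_R}\|(\Delta+c)^kf\|_\delta$ for $k\ge br$. Lem.~\ref{lem:norms}(c) gives the first statement.
If there is a single class of Cartan subgroups, then $\cD=\widehat M_0$.
Otherwise, take $(P,\delta)\in\cD$ with $P\neq P_0$.
The vectors $(2j+1)\Lambda_\delta$ are again Harish-Chandra parameters. They belong to data $\delta_j$ that satisfy \eqref{eq:scale} with $L_j=\lceil\log[\delta_j]\rceil$.
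Now apply Thm.~\ref{thm:isolate}(i),(iii).
\end{proof}

\begin{req}
In \cite[Thm.~1]{OP1} and \cite[Thm.~1]{OP2}, Delorme's theorem for all of $C_r^\infty(G)$ is restated with a growth condition for $P_0$ only.
The functions $f_k$ of Example~\ref{ex:sl2} tend to zero in the corresponding seminorms, although $\|f_k\|_{L^1}\ge1$.
So in that statement, growth conditions for the other cuspidal parabolic subgroups have to be kept.
The issue does not arise for sections of a fixed homogeneous vector bundle, where only finitely many $\delta$ occur.
\end{req}

\section{Proof of the solvability criterion}\label{sect:proof}
\begin{proof}[Proof of Thm.~\ref{thm:main}]
Clearly (a) implies (c). We prove (b)$\Rightarrow$(c), (d)$\Rightarrow$(b), (d)$\Rightarrow$(a) and (c)$\Rightarrow$(d).

\medskip\noindent(b)$\Rightarrow$(c).
Let $E_1,\dots,E_p$ be the columns of $E$. Then $T\phi=\sum_i\phi_i*E_i$ defines a continuous map $T:C_c^\infty(G)^p\to C^\infty(G)^q$ with $DT\phi=\phi$.
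Apply it to a function $\phi$ that equals $h$ near $K$.

\medskip\noindent(d)$\Rightarrow$(b).
Let $b$ belong to $R$ as in Thm.~\ref{thm:regular}. For $b'>0$ and $g\in C_c^\infty(G)$ put
\[
\mathbf p(g)=\sup\big\{([\delta]+|\nu|)^{b'}\|\pi_{\delta,\nu}(g)\|:\delta\in\cD,\ |\re\nu|\le b'\log[\delta]\big\}.
\]
By Lem.~\ref{lem:norms}(a),(b), we have $\mathbf p(g)\le\|(\Delta+c)^kg\|_{L^1}$ if $g\in C_r^\infty(G)$ and $k\ge b'(1+r)$.
So $\mathbf p$ is a continuous seminorm on the inductive limit $C_c^\infty(G)$.

For each $\delta\in\cD_R$, some minor satisfies $|D_I|_\delta\ge[\delta]^{-R}$.
We divide by $\gamma(D_I)(\Lambda_\delta+\cdot)$, using \eqref{eq:symbol} and Lem.~\ref{lem:div}.
If $b'$ is large enough, Thm.~\ref{thm:regular} gives
\begin{equation}\label{eq:apriori}
\|f\|_*\le C\max_I\mathbf p(D_I^tf),\qquad f\in C_c^\infty(G).
\end{equation}
By Cramer's rule there are $q\times p$-matrices $J_I$ over $Z(\fg)$ with $DJ_I=D_I\,\mathrm{Id}_p$. Thus
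\begin{equation}\label{eq:cramer}
D_I^tf=J_I^tD^tf,\qquad f\in C_c^\infty(G)^p .
\end{equation}
Apply \eqref{eq:apriori} to the components of $\Delta^kf$, and use Lem.~\ref{lem:norms}(c).
Since $\Delta$ commutes with $Z(\fg)$, we obtain a continuous seminorm $\mathbf q$ on $C_c^\infty(G)^q$ with $|f(e)|\le\mathbf q(D^tf)$ for all $f\in C_c^\infty(G)^p$.
By the Hahn-Banach theorem, the functional $D^tf\mapsto f_i(e)$ extends to a distribution $E_i$ with values in $\C^q$. These are the columns of $E$.

\medskip\noindent(d)$\Rightarrow$(a).
By what we have proved, the map $T$ exists.
A continuous linear map between Fr\'echet spaces is surjective if its transpose is injective and has weak$^*$ closed range. Closedness may be tested on equicontinuous sets \cite[Ch.~37]{Tr}.
For a compactly supported distribution $f$ with values in $\C^p$, we have
\begin{equation}\label{eq:recover}
f(\phi)=(D^tf)(T\phi),\qquad\phi\in C_c^\infty(G)^p .
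\end{equation}
So $D^t$ is injective.
If $D^tf$ is supported in $B_r$, then so is $f$.
For smooth $f$ this follows from \eqref{eq:cramer} and Cor.~\ref{cor:PW}(b), because $\widehat M_0\subset\cD_R$. It follows in general by convolving on the left with an approximate identity.

Now let $D^tf_\iota\to g$ be an equicontinuous, weak$^*$ convergent net.
Its members are supported in a fixed $B_r$, and so are the $f_\iota$.
Let $\chi\in C_c^\infty(G)$ equal $1$ near $B_r$.
By \eqref{eq:recover}, $f_\iota$ converges to the compactly supported distribution $f:h\mapsto g(T(\chi h))$. Hence $g=D^tf$.

\medskip\noindent(c)$\Rightarrow$(d).
For $l\in\N$, consider the set of all $h\in C^\infty(G)^p$ with
\[
\Big|\int_G h\cdot F\Big|\le l\,\|D^tF\|_{C^l}\qquad\text{for all }F\in C^\infty_{1/l}(G)^p .
\]
These sets are closed, convex and balanced.
They cover $C^\infty(G)^p$ by (c), since every neighborhood of $K$ contains some $B_{1/l}$.
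By Baire's theorem, one of them is a neighborhood of zero.
So there are $l\in\N$ and a continuous seminorm $\mathbf n$ on $C^\infty(G)^p$ such that the integral is bounded by $\mathbf n(h)\|D^tF\|_{C^l}$ for all $h$. With $h=\overline F$ and $r=1/l$ we get
\begin{equation}\label{eq:baire}
\|F\|_{L^2}^2\le\mathbf n(\overline F)\,\|D^tF\|_{C^l},\qquad F\in C_r^\infty(G)^p .
\end{equation}

Suppose that (d) fails. Then there are $\delta_j\in\cD_j$ with $|D|_{\delta_j}<[\delta_j]^{-j}$.
Put $L_j=\lceil\sqrt j\,\log[\delta_j]\rceil$, and pass to a subsequence with constant $P$.
Then \eqref{eq:scale} holds, and $|D|_{\delta_j}$ is negligible.
After passing to a further subsequence, every minor $\Theta$ of $D$, of any size, satisfies one of two alternatives: $|\Theta|_{\delta_j}$ is negligible, or $|\Theta|_{\delta_j}^{-1}$ is moderate.
The empty minor $1$ is of the second kind. Fix a minor $\Theta$ of the second kind whose size $s$ is maximal. Then $s<p$.

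Add one further row of $D$ to the rows of $\Theta$.
The cofactors give a row vector $V$ of length $p$ over $Z(\fg)$, one of whose entries is $\pm\Theta$, such that each entry of $VD$ is zero or, up to sign, a minor of size $s+1$.
Along a subsequence, the polynomials $\gamma(\Theta)(\Lambda_{\delta_j}+\cdot)/|\Theta|_{\delta_j}$ converge to a non-zero polynomial on $\fa_\C$.
Choose a generic $\nu_0\in\fa$ such that the limit does not vanish at $i\nu_0$.

Let $f_j\in C_r^\infty(G)$ be given by Thm.~\ref{thm:isolate}, and put $F_j=V^tf_j\in C_r^\infty(G)^p$.
This sequence is moderate, and $D^tF_j=(VD)^tf_j$ is negligible by (ii).
By \eqref{eq:baire}, $\|F_j\|_{L^2}$ is negligible, and hence so is $\|F_j\|_{L^1}$.
On the other hand, (i) gives, for some $c>0$ and all large $j$,
\[
\|F_j\|_{L^1}\ge\|\pi_{\delta_j,i\nu_0}(\Theta^tf_j)\|\ge\tfrac12|\gamma(\Theta)(\Lambda_{\delta_j}+i\nu_0)|\ge c\,|\Theta|_{\delta_j}.
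\]
This contradicts the choice of $\Theta$.
\end{proof}

\section{The case $G=\SL(2,\R)^n$ and other examples}\label{sect:ex}
We call $D$ \emph{solvable} if it satisfies the conditions of Thm.~\ref{thm:main}.
In checking (d), one may ignore a constant factor and finitely many data with $P\ne P_0$, since $R$ can be increased.

\begin{exmp}
Let $G$ be non-compact, and let $D$ be a non-zero polynomial in the Casimir operator.
For $P\ne G$, the leading term of $\gamma(D)(\Lambda_\delta+\nu)$ in $\nu$ is non-zero and independent of $\delta$.
For $P=G$, the numbers $|\gamma(D)(\Lambda_\delta)|$ are bounded away from zero outside a finite set of data.
So $D$ is solvable, and we recover the theorem of Rauch and Wigner \cite{RW}.
\end{exmp}

\begin{cor}
All non-zero $D\in Z(\fg)$ are solvable if and only if $\fg\cong\mathfrak{sl}(2,\R)$ or $\fg\cong\mathfrak{sl}(3,\R)$.
\end{cor}
\begin{proof}
Every proper affine subspace of $\fh_P$ lies in the zero set of a non-zero $W$-invariant polynomial.
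If $\fg$ is not split, then $\Lambda_\sigma+\fa_0$, for $\sigma\in\widehat M_0$, is such a subspace, and the resulting operator violates (d).
If $K$ has rank at least two, choose $(P,\delta)$ such that $\ft$ is a Cartan subalgebra of $\fk$.
Then $\R\Lambda_\delta+\fa$ is a proper subspace, and the resulting operator violates (d) along the data with parameters $(2j+1)\Lambda_\delta$.

The split algebras for which $\fk$ has rank one are $\mathfrak{sl}(2,\R)$ and $\mathfrak{sl}(3,\R)$. In these cases let $D\ne0$.
For $P=P_0$ we have $\ft=0$, so $|D|_\delta$ is a positive constant.
For $P\neq P_0$ we have $\dim\ft=1$. Some coefficient of $\nu\mapsto\gamma(D)(\Lambda+\nu)$ is then a non-zero polynomial in the single variable $\Lambda$.
It is bounded away from zero outside a finite set of data.
\end{proof}

Now let $G=\SL(2,\R)^n$. Let $\Omega_i$ be the Casimir operator of the $i$-th factor, scaled and shifted so that it acts on $\delta_{\pm k}$ by $k^2$.

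\begin{cor}
\begin{itemize}
\item[(a)] For $n=2$ and $a>0$, the operator $\Omega_1-a^2\Omega_2$ is solvable if and only if $a$ is neither rational nor a Liouville number.
\item[(b)] Let $Q$ be a polynomial with integer coefficients. Then $Q(\Omega_1,\dots,\Omega_n)$ is solvable if and only if there is $C>0$ such that all solutions of $Q(k_1^2,\dots,k_n^2)=0$ in positive integers satisfy
\[
\min_ik_i\le C\log\big(2+\max_ik_i\big).
\]
\end{itemize}
\end{cor}
\begin{proof}
A datum $\delta$ consists of a set $I\subset\{1,\dots,n\}$, representations $\delta_{\pm k_i}$ for $i\in I$, and characters of $\{\pm1\}$ in the other factors.
Up to bounded factors, $d(\delta)$ is $\min_Ik_i$ and $[\delta]$ is $2+\max_Ik_i$.
In the same sense, $|Q(\Omega_1,\dots,\Omega_n)|_\delta$ is the largest modulus of a coefficient of the polynomial obtained from $Q$ by substituting $k_i^2$ for $i\in I$.

(a) If $I\ne\{1,2\}$, one of these coefficients is $1$ or $-a^2$.
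For $I=\{1,2\}$, only the pairs with $|k_1-ak_2|\le1$ matter, and all but finitely many of them lie in any given $\cD_R$.
So (d) says that, for some $C$, the inequality $|k_1-ak_2|<k_2^{-C}$ has only finitely many solutions.

(b) Here $|D|_\delta$ is either zero or at least a fixed positive constant.
So (d) says that $d(\delta)/\log[\delta]$ is bounded on the data with $|D|_\delta=0$.
Such a datum with $I\neq\emptyset$ gives a solution of the equation with the same minimum and maximum, by setting $k_i=\max_{l\in I}k_l$ for $i\notin I$.
Such a datum with $I=\emptyset$ exists only for $Q=0$, and then both conditions fail.
\end{proof}

\end{document}
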